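\documentclass[oneside,english]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tX}{\tilde X}
\newcommand{\tY}{\tilde Y}
\newcommand{\tl}{\tilde\ell}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Displacement exponents of a random walk surviving in a Poisson system of moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple random walk on $\Z^d$ is killed at a finite rate by the particles of a Poisson
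system of independent random walks, and is conditioned, under the annealed law, to survive
up to time $t$. Its maximal displacement is shown to be $t^{1/3+o(1)}$, $t^{o(1)}$ and
$t^{1/4+o(1)}$ in dimensions $1$, $2$ and $3$, respectively. In dimension $4$ it is
$o(\sqrt t)$ and at least of order $\sqrt{t/\log t}$. In dimensions $d\ge5$ an invariance
principle holds for every finite killing rate. The walk is therefore diffusive if and only
if $d\ge5$.
\end{abstract}

AMS subject classification: primary 60K37, 60F17, secondary 60K35, 82B41\\

Key words: Moving traps; Poisson particle system; Occupation time; Laplace functional;
Subdiffusivity; Griffiths inequality; Invariance principle.

\section{Introduction}

Place independent Poisson numbers of particles, with mean $\nu>0$, on the sites of $\Z^d$,
and let them move as independent continuous time simple random walks with jump rate
$\rho>0$. We call them traps and write $\xi_s(x)$ for their number at site $x$ at time $s$.
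Another independent simple random walk $X$, with jump rate $\kappa>0$ and $X_0=0$, is killed
at rate $\gamma\xi_s(X_s)$, where $\gamma\in(0,\infty]$. We find, in every dimension, the
exponent of the distance travelled by $X$ when it is conditioned to survive for a long time.

\subsection{Annealed path measure}

Let $\P$ be the law of $X$. The survival probability of a given path, averaged over the
traps, and the law of the conditioned walk are
\[
W_t(X)=\E^{\xi}\exp\Big\{-\gamma\int_0^t\xi_s(X_s)\,ds\Big\},\qquad
\P_t(dX)=\frac{W_t(X)}{Z_t}\,\P(dX),
\]
where $Z_t=\E W_t(X)$. For $\gamma=\infty$ (hard traps) we read $e^{-\gamma\ell}$ as
$\one\{\ell=0\}$. Put $\|X\|_t=\sup_{s\le t}|X_s|$.

The asymptotics of $\log Z_t$ were found in \cite{DGRS}. Much less is known about $\P_t$;
see the survey \cite{ADS2}. For $d=1$, Athreya, Drewitz and Sun \cite{ADS1} proved that there
is $a>0$ such that, for all $\epsilon>0$,
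\begin{equation}\label{eq:ADS}
\P_t\big(at^{1/3}<\|X\|_t<t^{11/24+\epsilon}\big)\to1 .
\end{equation}
In the Brownian version of the model \"Oz \cite{Oz} lowered $11/24$ to $5/11$. The value
$1/3$ has been expected to be the true one. For $d\ge6$ and small $\gamma$ an invariance
principle was obtained in \cite{ADS3}. We know of no earlier result on the order of the
displacement in dimensions $2$ to $5$.

\subsection{Laplace functional}

The weight $W_t(X)$ is the Laplace functional of the occupation time of the trap system,
taken at the test function $\gamma\one\{x=X_s\}$. We follow the scheme by which Mi\l o\'s
\cite{Mi}, after \cite{BGT}, treats such functionals. The Poisson formula reduces the problem
to one particle. The one-particle functional solves an integral equation and is dominated by
its linearization. The quadratic term is then isolated and shown to decide the answer.

Let $\M$ be the $\sigma$-finite law of a two-sided trap path $(Y_s)_{s\in\R}$ with $Y_0$
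distributed by counting measure. Let $p_u$ be its transition kernel, and let $\ell[r,s]$ be
the time in $[r,s]$ during which $Y=X$. Then
\begin{equation}\label{eq:laplace}
W_t(X)=\exp\Big\{-\nu\int\big(1-e^{-\gamma\ell[0,t]}\big)\,d\M\Big\}.
\end{equation}
For $\gamma<\infty$ the function $v(x,s)=1-\M[e^{-\gamma\ell[0,s]}\mid Y_s=x]$ takes values
in $[0,1]$ and satisfies
\begin{equation}\label{eq:v}
v(x,s)=\gamma\int_0^s p_{s-r}(x-X_r)\big(1-v(X_r,r)\big)\,dr .
\end{equation}
This is the integral equation of \cite{Mi} without branching. The quadratic term of
$\log W_t$ is the attraction
\[
\nu\gamma^2\iint_{0<r<s<t}p_{s-r}(X_s-X_r)\,dr\,ds .
\]
For a fixed test function this quadratic form gives the covariance of the occupation time
fluctuations. Here the test function is not small, so the higher terms do not vanish. We have
to show that they do not change the order of the attraction.

\subsection{General notation}

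We write $x=(x^1,\dots,x^d)$, $|x|=\max_k|x^k|$, and $e_k$ for the unit vectors. The path $X$
is extended to all times as a constant before $0$ and after $t$. For an interval $I$ we put
$\osc(I)=\max_{r,s\in I}|X_s-X_r|$, and $N(I)$ is the number of jumps of $X$ in $I$.
Expectation under $\P_t$ is $\E_t$. Positive constants $C,c$ may depend on the model and on
the parameters $K,\eta,p$ introduced below. They never depend on $t$, on the path, or on the
small parameter $\delta$.

\subsection{Folding method}\label{sub:fold}

Let $\tilde x=(|x^1|,x^2,\dots,x^d)$ be the point $x$ folded in the hyperplane $\{x^1=0\}$.
We call $\tilde x^1$ its height. An excursion of a path is a maximal subinterval of $[0,t]$ on
which the path is off the hyperplane. The path $X$ is determined by $\tX$ and by the signs
$\varepsilon_\alpha=\pm1$ of its excursions $\alpha$. To treat all parallel hyperplanes at
once we use the $\sigma$-finite measure
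\[
\bar\P_t=\sum_{a\in\Z}\P_t(X-ae_1\in\cdot).
\]
Let $\tl(A)$ be the time in $A\cap[0,t]$ during which $\tY=\tX$. For an excursion $\alpha$ of
$X$ and an excursion $j$ of $Y$ put $\ell_{\alpha j}=\tl(\alpha\cap j)$ and
$\theta_{\alpha j}=1-e^{-\gamma\ell_{\alpha j}}$. The coupling of two different excursions of
$X$ is
\begin{equation}\label{eq:J}
J(\alpha,\beta)=\frac\nu4\int\sum_j\theta_{\alpha j}\theta_{\beta j}\,
e^{-\gamma(\tl(\R)-\ell_{\alpha j}-\ell_{\beta j})}\,d\M .
\end{equation}
It depends only on $\tX$. We use the same notation for any hyperplane $\{x^k=a\}$, $a\in\Z$.
We will see that, given $\tX$, the signs form a ferromagnet. Two excursions with a large
coupling therefore lie on the same side of the hyperplane, with high probability.

\section{Displacement theorems}

There are three theorems. The first gives the upper bounds in low dimensions.

\begin{thm}\label{thm:upper}
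Let $d\in\{1,2,3\}$ and $\gamma<\infty$, or let $d=1$ and $\gamma=\infty$. Put
$\chi_1=1/3$, $\chi_2=0$, $\chi_3=1/4$. Then for every $\epsilon>0$
\[
\P_t\big(\|X\|_t\le t^{\chi_d+\epsilon}\big)\to1\qquad\text{as }t\to\infty .
\]
\end{thm}

The second shows that $1/4$ is sharp and deals with the critical dimension.

\begin{thm}\label{thm:lower}
Let $d\ge3$ and $\gamma<\infty$. Let $\sigma_t$ be $t^{1/4}$ for $d=3$, $\sqrt{t/\log t}$ for
$d=4$, and $\sqrt t$ for $d\ge5$. Then
\[
\limsup_{t\to\infty}\P_t(|X_t|\le a\sigma_t)\le Ca\qquad\text{for all }a>0 .
\]
If $d=4$, then moreover $\|X\|_t/\sqrt t\to0$ in $\P_t$-probability.
\end{thm}

The third extends \cite{ADS3} to dimension $5$ and to all finite killing rates.

\begin{thm}\label{thm:ip}
Let $d\ge5$ and $\gamma<\infty$. Under $\P_t$ the process $(X_{\theta t}/\sqrt t)_{\theta\in[0,1]}$
converges in law in $D([0,1],\R^d)$ to $\sigma B$, where $B$ is a standard Brownian motion and
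$\sigma\in(0,\infty)$.
\end{thm}

\begin{rem}
Combine these theorems with the lower bound in \eqref{eq:ADS}. For $\gamma<\infty$ the ratio
$\log(2+\|X\|_t)/\log t$ converges in $\P_t$-probability to
\[
\tfrac13,\quad0,\quad\tfrac14,\quad\tfrac12\qquad\text{for }d=1,\ d=2,\ d=3,\ d\ge4,
\]
respectively. In particular the exponent is not monotone in $d$. Heuristically, a displacement
$x\le\sqrt u$ sustained for a time $u$ costs $x^2u^{1-d/2}$ in the quadratic term. This gives
$1/4$ for $d=3$ and makes $d=4$ critical. For $d=2$ the cost is reduced by logarithms. For
$d=1$ it is reduced by a factor $1/t$, which leads to the balance $x^3\approx t$.
\end{rem}

\begin{rem}
Several tools come from elsewhere. Turning reflections into Ising spins goes back to Wolff
\cite{W}; it is applied to random surfaces in \cite{CP}. Reflections were used for moving
traps by Peres and Sousi \cite{PS}, in the form of rearrangement inequalities. The integration
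by parts behind Theorem \ref{thm:lower} is an argument of Cram\'er--Rao type. The expansion
into intervals behind Theorem \ref{thm:ip} follows the treatment of the polaron in
\cite{MV,BP}. Subdiffusivity of Brownian paths with attractive pair potentials is proved in
\cite{BSS} by Gaussian correlation inequalities. The weight \eqref{eq:laplace} is not of that
form.
\end{rem}

\begin{rem}
We do not remove the factor $t^\epsilon$ in Theorem \ref{thm:upper}, nor do we prove that
$\sqrt{t/\log t}$ is the exact order for $d=4$. Hard traps are covered only for $d=1$. The
folding requires nearest neighbour jumps, whereas \cite{ADS1} allows more general ones.
\end{rem}

\section{Proofs}

The upper bounds rest on the folding method. We first show that the signs form a ferromagnet
and deduce that $X$ is at most diffusive. We then show that a path which travels too far must
put two strongly coupled excursions on opposite sides of some hyperplane. The lower bounds use
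a bound on the second differences of $\log W_t$, obtained from \eqref{eq:v}. For $d\ge5$ the
attraction decays fast enough to give regeneration times.

Let $q_u$ be the kernel of a trap killed on $\{x^1=0\}$. The following standard estimates are
justified in the Appendix.

\begin{fact}\label{fact:kernel}
Let $x^1,y^1\ge1$.
\begin{enumerate}
\item For $i=0,1,2$, the lattice differences of $p_u$ of order $i$ are bounded by
$C(1+u)^{-(d+i)/2}$. Also $q_u(x,y)\le Cx^1y^1(1+u)^{-d/2-1}$.
\item If $u\ge1$ and $x^1,y^1,|x-y|\le K\sqrt u$, then $q_u(x,y)\ge cx^1y^1u^{-d/2-1}$.
\item $\sum_yq_u(x,y)$ lies between two constant multiples of $\min(1,x^1/\sqrt u)$.
\item Let $d=2$ and $C\le R\le t$. A trap started at Euclidean distance at least $2R$ from a
point stays at distance more than $R$ from it for time $t$ with probability at least
$c/\log t$.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:ferro}
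Let $\gamma\in(0,\infty]$. Under $\bar\P_t$, given $\tX$, the law of the signs is invariant
under $\varepsilon\mapsto-\varepsilon$. For $\alpha\ne\beta$ the conditional mean of
$\varepsilon_\alpha\varepsilon_\beta$ is at least $\tanh J(\alpha,\beta)\ge0$. In particular
$\varepsilon_\alpha\neq\varepsilon_\beta$ has conditional probability at most
$e^{-2J(\alpha,\beta)}$.
\end{lem}

\begin{proof}
Reflecting one excursion preserves both $\sum_a\P(X-ae_1\in\cdot)$ and the law $\M$ of
$(Y_s)_{s\in[0,t]}$. Since $W_t$ is translation invariant, the conditional law of
$\varepsilon$ is proportional to $W_t$. Also, in \eqref{eq:laplace} we may average over
independent uniform signs $\varsigma_j$ of the excursions of $Y$. Only the paths for which
$\tY$ meets $\tX$ contribute, and they have finite measure.

Let $\ell_0$ be the time that $X$ and $Y$ spend together on the hyperplane. Then
\[
e^{-\gamma\ell[0,t]}=e^{-\gamma\ell_0}\prod_{\alpha,j}
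\Big(1-\frac{\theta_{\alpha j}}2-\frac{\theta_{\alpha j}}2\,\varsigma_j\varepsilon_\alpha\Big).
\]
Replace $\varsigma$ by $-\varsigma$, expand the product and average over $\varsigma$. A term
survives only if each $\varsigma_j$ occurs an even number of times. It is then a monomial of
even degree in $\varepsilon$ with a nonnegative coefficient. Hence
\[
\log W_t=\text{const}(\tX)+\sum_{A\ne\emptyset,\ |A|\text{ even}}J_A\prod_{\alpha\in A}\varepsilon_\alpha,
\qquad J_A\ge0 .
\]
Keep only the terms which take $\varsigma_j\varepsilon_\alpha$ and
$\varsigma_j\varepsilon_\beta$ for a single $j$, and use $1-\theta/2\ge1-\theta$ in the other
factors. This shows that $J_{\{\alpha,\beta\}}\ge J(\alpha,\beta)$. By the second Griffiths
inequality \cite{KS}, the mean of $\varepsilon_\alpha\varepsilon_\beta$ is nondecreasing in
each $J_A\ge0$. If all other coefficients are set to zero, it equals
$\tanh J_{\{\alpha,\beta\}}$.
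\end{proof}

Take $r<s<s'$ and put $A=X^1_s-X^1_r$, $B=X^1_{s'}-X^1_s$. Fold in the hyperplane through
$X_s$, that is, restrict $\bar\P_t$ to $\{X_s^1=0\}$. The sign of $AB$ is minus the product of
the signs at $r$ and $s'$. For odd $i,j$ the lemma therefore gives
\begin{equation}\label{eq:neg}
\E_t[A^iB^j]\le-\E_t\big[|A|^i|B|^j\tanh J\big]\le0,
\end{equation}
where $J$ is the coupling of the excursions containing $r$ and $s'$.

\begin{lem}\label{lem:apriori}
Let $\gamma\in(0,\infty]$ and $t\ge1$.
\begin{enumerate}
\item If $I\subset[0,t]$ has length $1$, then $\P_t(N(I)=n)\le C(2n+1)^d\kappa^n/n!$. Given
the jumps outside $I$, the event $N(I)\ge1$ has probability at least $c$.
\item For every even $p$ and $0\le r<s\le t$ we have $\E_t|X_s-X_r|^p\le C(1+s-r)^{p/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $I=[s,s+1]$ and $\Delta=X_{s+1}-X_s$. Let $G$ be an event which fixes $N(I)$ and
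$\Delta^2,\dots,\Delta^d$. It is determined by $\tX$. For $m\ge2$ and $h=\lfloor m/2\rfloor$,
Lemma \ref{lem:ferro} gives
\begin{align*}
\P_t(\Delta^1=m,G)&=\bar\P_t(X^1_s=-h,\ X^1_{s+1}=m-h,\ G)\\
&\le\bar\P_t(X^1_s=-h,\ X^1_{s+1}=h-m,\ G)=\P_t(\Delta^1=2h-m,G).
\end{align*}
Here $|2h-m|\le1$. Negative $m$ are symmetric. Doing this in each coordinate, we obtain
\[
\P_t(N(I)=n)\le(2n+1)^d\,\P_t(N(I)=n,\ |\Delta|\le1).
\]
Now condition on the path outside $I$, including $\Delta$. Let $W'$ be \eqref{eq:laplace}
computed without the contacts in $I$. The traps which meet $X$ during $I$ have $\M$-measure at
most $1+\rho+N(I)$. Hence
\[
W'e^{-\nu(1+\rho+N(I))}\le W_t\le W' .
\]
If $|\Delta|\le1$, compare with the paths which realize $\Delta$ in at most $d$ jumps. This
bounds the conditional probability of $N(I)=n$ by $C\kappa^n/n!$. For the last claim only the
case $\Delta=0$ needs an argument, and there we compare with the paths which make two jumps.

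2. Write $\|\cdot\|$ for the norm in $L^p(\P_t)$. By \eqref{eq:neg} and H\"older's inequality,
\[
\|A+B\|^p\le\sum_{j\text{ even}}\binom pj\|A\|^{p-j}\|B\|^j\le\big(\|A\|^2+p^2\|B\|^2\big)^{p/2}.
\]
Add increments over intervals of length at most $1$, one at a time, and use part 1.
\end{proof}

Two consequences will be used. First, Markov's inequality with large $p$ and a union bound
show that, for every $\delta>0$, with $\P_t$-probability tending to $1$,
\begin{equation}\label{eq:modulus}
|X_s-X_r|\le t^\delta(1+|s-r|)^{1/2}\qquad\text{for all }r,s .
\end{equation}
Second, let $u\to\infty$ with $[r,r+u]\subset[0,t]$. Then under $\P_t$ the processes
\begin{equation}\label{eq:tight}
\big((X_{r+\theta u}-X_r)/\sqrt u\big)_{\theta\in[0,1]}
\quad\text{are tight and have continuous limits.}
\end{equation}
This follows from the moment criterion \cite[Theorem 12.3]{B} for their interpolations at unit
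time steps, and from part 1 of the lemma.

We now put $J$ into a form suited to lower bounds. Let $r<s$ be times at which $X$ is off the
hyperplane. Let $\M_{r,s}$ be the restriction of $\M$ to the event
\[
\{Y_r=\tX_r,\ Y_s=\tX_s,\ Y^1>0\text{ on }[r,s]\}.
\]
Its mass is $q_{s-r}(\tX_r,\tX_s)$. After normalization, $Y$ consists of three independent
pieces: a bridge in the half-space, and two outer walks, one running backward from $r$ and one
forward from $s$.

\begin{fact}\label{fact:J}
Let $I_1\subset\alpha$ and $I_2\subset\beta$ be intervals, with $\alpha$ before $\beta$. For
$r\in I_1$ and $s\in I_2$ let $\cN=\cN_{r,s}\subset\alpha\cup\beta$ be a set of times. Let $H$
be the event that $Y^1>0$ on the convex hull of $\cN\cup\{r,s\}$. Then, with
$\gamma'=\max(\gamma,1)$,
\[
J(\alpha,\beta)\ge c\int_{I_1}\int_{I_2}
\M_{r,s}\Big[(1+\tl(\cN))^{-2}e^{-\gamma'\tl(\cN^c)};\,H\Big]\,ds\,dr .
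\]
\end{fact}

\begin{proof}
In \eqref{eq:J} use $1-e^{-\gamma\ell}\ge\min(\gamma,1)\,\ell/(1+\ell)$, and write the
numerators $\ell_{\alpha j}$ and $\ell_{\beta j}$ as integrals over $r$ and $s$. Then $j$ is
the excursion of $Y$ containing $[r,s]$. On $H$ every contact during $\cN$ is counted in
$\ell_{\alpha j}$ or in $\ell_{\beta j}$. For the remaining parts of these two times use
$(1+\ell+\ell')^{-1}\ge(1+\ell)^{-1}e^{-\ell'}$.
\end{proof}

\begin{lem}\label{lem:bridge}
Let $\eta\in(0,1)$, $u\ge1/\eta$ and $1\le x\le\sqrt u/\eta$. Let $I_1\subset\alpha$ and
$I_2\subset\beta$ be intervals of equal length $w$, with $s-r\in[\eta u,u]$ for all $r\in I_1$,
$s\in I_2$. Suppose that the height of $\tX$ is at least $\eta x$ on $I_1\cup I_2$. Suppose
also that its height and its oscillation are at most $x/\eta$ on the convex hull of
$I_1\cup I_2$. Then the following hold for $r\in I_1$, $s\in I_2$.
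\begin{enumerate}
\item $\M_{r,s}$ has mass at least $cx^2u^{-d/2-1}$.
\item Fix a time at distance $v$ from $\{r,s\}$. Under the normalized $\M_{r,s}$, the
probability that $\tY=\tX$ at this time is at most $C(1+v)^{-d/2}$. If the time lies in
$[r,s]$, it is also at most $Cx^2(1+v)^{-d/2-1}$.
\item If $d\ge3$ and $\gamma<\infty$, then $J(\alpha,\beta)\ge cw^2x^2u^{-d/2-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 is Fact \ref{fact:kernel}.2. For the outer walks part 2 is the bound on $p_v$. For the
bridge let $v\le(s-r)/2$ and $z=\tX_{r+v}$. The probability in question is
\[
q_v(\tX_r,z)\,\frac{q_{s-r-v}(z,\tX_s)}{q_{s-r}(\tX_r,\tX_s)}\le Cq_v(\tX_r,z),
\]
by Fact \ref{fact:kernel}.1 and part 1. Both bounds follow, and the other half of the bridge is
symmetric. If $d\ge3$, part 2 shows that $\tl(\R)$ has mean at most $C$. Part 3 now follows
from Fact \ref{fact:J} with $\cN=\emptyset$ and Jensen's inequality.
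\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

\subsubsection{Reduction to a deterministic statement}

Fix $K\ge1$ and $\delta\in(0,1/100)$. Call a path good if $\|X\|_t\le K\sqrt t$, if
\eqref{eq:modulus} holds, and if
\begin{equation}\label{eq:good}
J(\alpha,\beta)\le(\log t)^2
\end{equation}
for every hyperplane $\{x^k=a\}$ and every two excursions from it which have opposite signs and
each contain an integer time.

Fix $k$ and two integer times $i,j$. Consider the event that $\|X\|_t\le t/2$ and that
\eqref{eq:good} fails, for some $a$, for the excursions containing $i$ and $j$. Its probability
is at most the $\bar\P_t$-measure of the paths which have height at most $t$ at time $i$,
opposite signs at $i$ and $j$, and coupling above $(\log t)^2$. By Lemma \ref{lem:ferro} this
is at most $(2t+1)e^{-2(\log t)^2}$. Sum over $k,i,j$ and use \eqref{eq:modulus} and
\eqref{eq:tight}. We see that $\liminf_t\P_t(X\text{ is good})$ tends to $1$ as $K\to\infty$,
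whatever $\delta$ is.

It is therefore enough to prove that, for large $t$, every good path satisfies
\begin{equation}\label{eq:goal}
\|X\|_t\le t^{\chi_d+C\delta}.
\end{equation}
From now on $X$ is a fixed nonconstant good path, and $t$ is large in terms of $K$ and $\delta$.

\subsubsection{Choice of the scale}

Put $\zeta=1/4$ if $d=3$, and $\zeta=\delta$ if $d\le2$. Among the intervals in
$[0,\lceil t\rceil]$ with integer endpoints, let $I$ maximize
\[
\frac{\osc(I)}{(|I|+\osc(I)^2)^{\zeta}} .
\]
This ratio increases with the oscillation and decreases with the length. Put
\[
x=\osc(I),\qquad\tau=|I|+x^2\le Ct,\qquad w=\tau t^{-4\delta}.
\]
Comparing $I$ with $[0,\lceil t\rceil]$ gives
\begin{equation}\label{eq:global}
\|X\|_t\le Cx(t/\tau)^\zeta .
\end{equation}
If $x\le t^{10\delta}$, this already proves \eqref{eq:goal}. So assume that $x>t^{10\delta}$.

Let $y$ be the oscillation over the times within distance $v$ of $I$. Then
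\begin{equation}\label{eq:envelope}
y^2\le x^2\Big(1+\frac{2v+2}\tau\Big),\qquad\text{and hence}\qquad y\le x+\sqrt{2v+2}.
\end{equation}
Indeed, put $z=y/x\ge1$ and $\vartheta=(2v+2)/\tau$. Maximality gives
\[
z^{1/\zeta}\le1+\vartheta+(z^2-1)x^2/\tau\le\vartheta+z^2 .
\]
As $1/\zeta\ge4$, we get $z^2-1\le z^4-z^2\le\vartheta$. The second bound uses $x^2\le\tau$.

Next,
\begin{equation}\label{eq:window}
\osc(I')\le x/32\qquad\text{for every interval $I'$ of length at most }w .
\end{equation}
If $\tau\le t^\delta x^2$, this follows from \eqref{eq:modulus}, which gives
$\osc(I')\le2t^{-\delta/2}x$. If $\tau>t^\delta x^2$, a violation of \eqref{eq:window} would give
an interval whose ratio is at least
\[
\frac{x/32}{(w+2+x^2)^\zeta}\ge\frac{x/32}{(3t^{-\delta}\tau)^\zeta}>\frac x{\tau^\zeta},
\]
contrary to the choice of $I$.

\subsubsection{Estimates of the coupling}

\paragraph*{Choice of the excursions for $d=2,3$}

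Take two times in $I\cap[0,t]$ at which the positions of $X$ differ by $x$. They lie in a
subinterval of $[0,t]$ of length $\min(t,\tau)\ge c\tau$. This subinterval contains a third
time whose distance from both is at least $\min(t,\tau)/8$. By the triangle inequality, two of
the three times, say $r_0<s_0$, satisfy
\[
c\tau\le s_0-r_0\le\tau,\qquad|X^k_{s_0}-X^k_{r_0}|\ge x/2\quad\text{for some }k .
\]
Fold in the hyperplane $\{x^k=a\}$ with $a=\lfloor(X^k_{r_0}+X^k_{s_0})/2\rfloor$. By
\eqref{eq:window}, the height is at least $x/8$ at all times within distance $w$ of $r_0$ or
$s_0$. Those of these times that lie in $[0,t]$ belong to two excursions $\alpha,\beta$ with
opposite signs, and \eqref{eq:good} applies to them. By \eqref{eq:envelope} with $v=\tau$, the
oscillation and the height are at most $3x$ on $[r_0,s_0]$. So Lemma \ref{lem:bridge} applies
to
\[
I_1=[r_0,r_0+w/2],\qquad I_2=[s_0-w/2,s_0],
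\]
with $u=\tau$ and with $\eta$ depending only on $K$.

\paragraph*{Dimension three}

Lemma \ref{lem:bridge}.3 and \eqref{eq:good} give
$ct^{-8\delta}x^2\tau^{-1/2}\le(\log t)^2$. Hence $x\le t^{5\delta}\tau^{1/4}$, and
\eqref{eq:goal} follows from \eqref{eq:global}.

\paragraph*{Dimension two}

Put $v_0=\min(w/2,x^2)$ and $V=x^2t^{3\delta}$, so that $V/v_0\le2t^{7\delta}$. For $r\in I_1$
and $s\in I_2$ let $\cN$ be the set of times in $[0,t]$ within distance $v_0$ of $r$ or $s$.
Then $\cN\subset\alpha\cup\beta$. By \eqref{eq:global}, the path $X$ and its mirror image stay
in a Euclidean ball of radius $R=Cxt^\delta$.

We work under the normalized $\M_{r,s}$. Let $\cA$ be the event that each outer walk avoids the
hyperplane for time $v_0$, and after time $V$ is at distance at least $2R$ from the centre of
the ball. For each walk the first requirement has probability at least $c$, by Fact
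\ref{fact:kernel}.3. The second fails with probability at most $CR^2/V\le Ct^{-\delta}$. So
$\cA$ has probability at least $c$, and $\cA\subset H$.

Condition on the path of $Y$ during $[r-V,s+V]$. On $\cA$, Fact \ref{fact:kernel}.4 shows that
with probability at least $c(\log t)^{-2}$ there is no contact outside this interval. Put
$\ell'=\tl([r-V,s+V]\setminus\cN)$. By Lemma \ref{lem:bridge}.2, the mean of $\tl(\cN)$ is at
most $C\log t$, and the mean of $\ell'$ is at most
\[
C\int_{v_0}^V\frac{dv}v+C\int_{v_0}^\infty\min\Big(\frac1v,\frac{x^2}{v^2}\Big)dv\le C\delta\log t .
\]
The same bounds, with another $C$, hold given $\cA$. By Jensen's inequality the mean of
$(1+\tl(\cN))^{-2}e^{-\gamma'\ell'}$ given $\cA$ is at least $t^{-C\delta}$. Fact \ref{fact:J}
and Lemma \ref{lem:bridge}.1 now yield
\[
J(\alpha,\beta)\ge t^{-C\delta}w^2x^2\tau^{-2}\ge t^{-C\delta}x^2 .
\]
By \eqref{eq:good} we have $x\le t^{C\delta}$, and \eqref{eq:goal} follows from
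\eqref{eq:global}.

\paragraph*{Dimension one}

Here the trap has to stay above the folded path, except near two extreme points. Let
$r_0<s_0$ be times in $I\cap[0,t]$ at which $X$ takes its two extreme values over $I$. Put
$u=s_0-r_0$. Then $31w\le u\le\tau$, by \eqref{eq:window}. Fold at the level
$\lfloor(X_{r_0}+X_{s_0})/2\rfloor$ and put $m=\lceil x/2\rceil$. The heights at $r_0$ and $s_0$
are $m$ or $m-1$. By \eqref{eq:envelope} and \eqref{eq:global},
\begin{equation}\label{eq:env1}
\begin{gathered}
\tX\le m\ \text{ on }I,\qquad\tX\le Cxt^\delta\ \text{ at all times},\\
\tX\le m+\sqrt{2v+2}\ \text{ within distance $v$ of }I .
\end{gathered}
\end{equation}
Let $\cN$ be the set of times in $[0,t]$ within distance $w$ of $r_0$ or $s_0$. By
\eqref{eq:window} it lies in two excursions $\alpha,\beta$ with opposite signs, to which
\eqref{eq:good} applies. Put
\[
D=\lfloor\min(\sqrt w,x/32)\rfloor\ge cxt^{-2\delta},\qquad b=m-3D>0,\qquad w'=\tau t^{-7\delta},
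\]
and let $I_1=[r_0,r_0+w']$ and $I_2=[s_0-w',s_0]$. By \eqref{eq:modulus} and
\eqref{eq:window}, the oscillation on each of $I_1,I_2$ is at most $D$. Using also
\eqref{eq:window} and \eqref{eq:env1} on $\cN$, we obtain
\[
D\le\tX-b\le3D\ \text{ on }I_1\cup I_2,\qquad\tX-b\le CD\ \text{ on }\cN .
\]

For $r\in I_1$ and $s\in I_2$ let $\cA$ be the event that $Y>b$ on $[r-t,s+t]$ and $Y>\tX$ on
$[0,t]\setminus\cN$. Then $\cA\subset H$, and $\tl(\cN^c)=0$ on $\cA$. Put
$Q=D^4u^{-3/2}t^{-1}$. We claim that
\begin{equation}\label{eq:claim}
\M_{r,s}(\cA)\ge t^{-C\delta}Q,\qquad\M_{r,s}[\tl(\cN);\cA]\le CDQ .
\end{equation}

For the first bound let $S_v=[m+3\sqrt v,m+4\sqrt v]$. Start a trap at a height in $[D,3D]$
above $b$ and run it for a fixed time in $[w/2,2w]$. By Fact \ref{fact:kernel}.2, it stays
above $b$ and ends in $S_w$ with probability at least $cD/\sqrt w$. We use this four times:
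from $r$ to each of the times $r_0\pm w$, and from $s$ to each of the times $s_0\pm w$.

On $[r_0+w,s_0-w]$ we keep the trap above $m$. By Fact \ref{fact:kernel}.2 the corresponding
kernel between two points of $S_w$ is at least $cwu^{-3/2}$. So the bridge contributes at least
$cD^2u^{-3/2}$.

Consider the walk running backward from $r_0-w$, and put $V=\tau t^{3\delta}$. For
$v=w,2w,4w,\dots$, as long as $v<V$, we ask it to pass from $S_v$ at time $r_0-v$ to $S_{2v}$ at
time $r_0-2v$ while staying above $m+\frac52\sqrt v$. By \eqref{eq:env1} it then stays above
$\tX$. By Donsker's theorem each step has probability at least $c$, uniformly in the starting
point. There are at most $C\delta\log t$ steps. After the last step we ask the walk to stay
above $m+\sqrt V$ for time $t$. This again keeps it above $\tX$. By Fact \ref{fact:kernel}.3 it
has probability at least $c\min(1,\sqrt{V/t})\ge c\sqrt{w/t}$. So this outer walk contributes
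at least $t^{-C\delta}D/\sqrt t$. The other outer walk is symmetric, and the first bound in
\eqref{eq:claim} follows.

For the second bound keep only the condition that $Y>b$ on $[r-t,s+t]$. Split the path at a
contact time in $\cN$. At that time $Y-b\le CD$. The piece between this time and the nearer of
$r,s$, of duration $v\le2w$, contributes at most
\[
C\min\big((1+v)^{-1/2},D^2(1+v)^{-3/2}\big),
\]
and the integral of this over $v$ is at most $CD$. What remains is a bridge of duration at least
$u/2$ and two outer walks of duration at least $t/2$. By Fact \ref{fact:kernel} they contribute
at most $CD^2u^{-3/2}$ and $CD/\sqrt t$ each. This proves \eqref{eq:claim}.

By \eqref{eq:claim} and Jensen's inequality,
$\M_{r,s}[(1+\tl(\cN))^{-2};\cA]\ge t^{-C\delta}Q/D^2$. Fact \ref{fact:J}, which allows
$\gamma=\infty$, gives
\[
J(\alpha,\beta)\ge t^{-C\delta}\,\frac{w'^2D^2}{u^{3/2}\,t}
\ge t^{-C\delta}\,\frac{x^2\sqrt\tau}t\ge t^{-C\delta}\,\frac{x^3}t .
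\]
By \eqref{eq:good} we have $x\le t^{1/3+C\delta}$, and \eqref{eq:goal} follows from
\eqref{eq:global}. Theorem \ref{thm:upper} is proved.

\subsection{Proof of Theorem \ref{thm:lower}}

\subsubsection{Second differences of the Laplace functional}

Regard $X$ as the set of its jumps $z=(s,e)$, where $s\in[0,t]$ and $e\in\{\pm e_k\}$. Write
$X^z$ for the path with the jump $z$ added.

\begin{lem}\label{lem:second}
Let $d\ge3$ and $\gamma<\infty$. For every path $X$ and all $z=(s,e)$, $z'=(s',e')$,
\[
\Big|\log\frac{W_t(X^{zz'})\,W_t(X)}{W_t(X^z)\,W_t(X^{z'})}\Big|\le C(1+|s-s'|)^{1-d/2}.
\]
\end{lem}

\begin{proof}
Let $u=s'-s\ge0$. By translation invariance we may keep the path on $[s,s']$ fixed. Adding $z$
then shifts the past by $-e$, and adding $z'$ shifts the future by $e'$. Let $f=v(\cdot,s)$, and
let $g$ be the analogous function for the contacts in $[s',t]$. Define the kernel
\begin{equation}\label{eq:T}
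T_{r,r'}(x,y)=\M\big[e^{-\gamma\ell[r,r']};\,Y_r=x,\ Y_{r'}=y\big]\le p_{r'-r}(y-x).
\end{equation}
In \eqref{eq:laplace} write each of $e^{-\gamma\ell[0,s]}$ and $e^{-\gamma\ell[s',t]}$ as one minus
a remainder. The only term of $\log W_t$ affected by both shifts is then
$\nu\langle f,T_{s,s'}g\rangle$. So we have to bound $\langle\nabla f,T_{s,s'}\nabla g\rangle$,
where $\nabla$ denotes a lattice difference.

By \eqref{eq:v}, $f$ is an integral of translates of $p_a$ over $a\ge0$, with weights between
$0$ and $\gamma$. The same is true of $g$. Put $k(a)=(1+a)^{(1-d)/2}$. Fact
\ref{fact:kernel}.1 gives
\[
|p_a*\nabla f|,\ |p_a*\nabla g|\le Ck(a),
\]
and
\[
|\langle\nabla f,p_u*\nabla g\rangle|
\le C\int_0^\infty\!\!\int_0^\infty\frac{da\,da'}{(1+u+a+a')^{d/2+1}}\le C(1+u)^{1-d/2}.
\]
Apply Duhamel's formula once from each end of $[s,s']$. With all times in $[s,s']$, it gives
\begin{align*}
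T_{s,s'}(x,y)={}&p_u(y-x)-\gamma\int p_{r-s}(X_r-x)\,p_{s'-r}(y-X_r)\,dr\\
&+\gamma^2\iint_{r<r'}p_{r-s}(X_r-x)\,T_{r,r'}(X_r,X_{r'})\,p_{s'-r'}(y-X_{r'})\,dr\,dr' .
\end{align*}
The first term has been estimated. Since $T_{r,r'}\le Ck(r'-r)$, the other two contribute at
most
\[
C(k*k+k*k*k)(u)\le Ck(u)\log^2(2+u)\le C(1+u)^{1-d/2},
\]
where the convolutions are taken on $[0,\infty)$.
\end{proof}

\subsubsection{The lower bound}

Under $\P$ the jumps form a Poisson process with intensity $\kappa/(2d)$. Put
\[
\lambda(z;X)=\frac\kappa{2d}\,\frac{W_t(X^z)}{W_t(X)} .
\]
For fixed $t$ this is bounded, since $e^{-\nu\gamma t}\le W_t\le1$. Let $dz$ denote integration
in $s$ and summation in $e$. Mecke's formula for the Poisson process gives
\begin{equation}\label{eq:mecke}
\E_t\sum_{z\in X}F(z,X\setminus z)=\E_t\int\lambda(z;X)F(z,X)\,dz .
\end{equation}
Define $S_k(X)=X^k_t-\int e^k\lambda(z;X)\,dz$. By \eqref{eq:mecke}, for square integrable $F$,
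\begin{equation}\label{eq:ibp}
\E_t[S_kF]=\E_t\int e^k\lambda(z;X)\big(F(X^z)-F(X)\big)\,dz .
\end{equation}
First take $F=S_k$. By Lemma \ref{lem:second},
\[
|\lambda(z';X^z)-\lambda(z';X)|\le C(1+|s-s'|)^{1-d/2}\lambda(z';X^z).
\]
Using \eqref{eq:mecke} twice, and then Lemma \ref{lem:apriori}.1, we obtain
\[
\E_tS_k^2\le\E_tN([0,t])+C\,\E_t\sum_{z\ne z'\in X}(1+|s-s'|)^{1-d/2}
\le Ct\sum_{1\le n\le t}n^{1-d/2}\le\frac{Ct^2}{\sigma_t^2}.
\]
Next let $x\ge1$ be an integer, let $\psi(n)=\max(-x,\min(n,x))$, and take $F=\psi(X^k_t)$. By
\eqref{eq:ibp} and \eqref{eq:mecke},
\[
\E_t[S_kF]=\E_t\sum_{z\in X}e^k\big(\psi(X^k_t)-\psi(X^k_t-e^k)\big).
\]
Every summand is nonnegative. On $\{|X_t|<x\}$ each jump in coordinate $k$ contributes $1$. Sum
over $k$ and use the Cauchy--Schwarz inequality to get
\[
\E_t\big[N([0,t]);\,|X_t|<x\big]\le Cxt/\sigma_t .
\]
By the last claim of Lemma \ref{lem:apriori}.1, $N([0,t])$ stochastically dominates a sum of
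$\lfloor t\rfloor$ independent Bernoulli variables with mean $c$. Hence
$\P_t(|X_t|<x)\le Cx/\sigma_t+o(1)$, which is the first assertion of the theorem.

\subsubsection{Subdiffusivity in dimension four}

Put
\[
\Lambda=\limsup_{u\to\infty}\ \sup_{t\ge u}\ \sup_{0\le r\le t-u}\frac1u\,\E_t(X^1_{r+u}-X^1_r)^2 .
\]
It is finite by Lemma \ref{lem:apriori}.2. In view of \eqref{eq:tight} it suffices to show that
$\Lambda=0$. Choose a sequence of triples $(t,r,u)$, with $u\to\infty$, along which the value
$\Lambda$ is approached and the processes in \eqref{eq:tight} converge in law. Call the
continuous limit $\omega$. By uniform integrability, $\E\,\omega^1(1)^2=\Lambda$.

Fix $0\le\theta_1<\theta_2<\theta_3\le1$, and let $A$ and $B$ be the increments of $X^1$ between
the three times $r+\theta_iu$. By \eqref{eq:neg} the second moment of an increment is
subadditive. Splitting $[r,r+u]$ at the three times, we get more precisely
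\[
\Lambda u\le\Lambda u-2\,\E_t\big[|A||B|\tanh J\big]+o(u).
\]
Here $J$ is the coupling of the excursions containing $r+\theta_1u$ and $r+\theta_3u$, for the
hyperplane through $X_{r+\theta_2u}$. Thus $\E_t[|A||B|\tanh J]=o(u)$.

Suppose that, with positive probability, $\omega^1(\theta_2)$ differs from both
$\omega^1(\theta_1)$ and $\omega^1(\theta_3)$. Then for some small $\eta$ the following holds
with probability bounded away from zero along the sequence. The hypotheses of Lemma
\ref{lem:bridge} are satisfied with $x=\sqrt u$ and
\[
I_1=[r+\theta_1u,\,r+(\theta_1+\eta)u],\qquad I_2=[r+(\theta_3-\eta)u,\,r+\theta_3u].
\]
On this event $|A||B|\ge\eta^2u$. Also $J\ge cu^2\cdot u\cdot u^{-3}=c$, because $d=4$. This
contradicts the previous paragraph.

So, almost surely, for all rational $\theta_1<\theta_2<\theta_3$, one of the two increments of
$\omega^1$ vanishes. By the intermediate value theorem a continuous function with this property
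is constant. Hence $\Lambda=0$, and Theorem \ref{thm:lower} is proved.

\subsection{Proof of Theorem \ref{thm:ip}}

\subsubsection{Regeneration}

For every pair of paths,
\[
1-e^{-\gamma\ell[0,t]}=\gamma\ell[0,t]
-\gamma^2\iint_{0<r<s<t}\one\{Y_r=X_r,\,Y_s=X_s\}\,e^{-\gamma\ell[r,s]}\,dr\,ds .
\]
Insert this in \eqref{eq:laplace}. With the notation \eqref{eq:T} we get
\[
W_t(X)=\exp\Big\{-\nu\gamma t+\iint_{0<r<s<t}U(r,s)\,dr\,ds\Big\},\qquad
U(r,s)=\nu\gamma^2T_{r,s}(X_r,X_s).
\]
The function $U(r,s)$ depends only on the increments of $X$ in $[r,s]$, and
$0\le U(r,s)\le C(1+s-r)^{-d/2}$.

Given $X$, sample a Poisson process of open intervals $(r,s)$ with intensity $U$. The joint law
of the path and the intervals is
\begin{equation}\label{eq:joint}
Z_t^{-1}e^{-\nu\gamma t}\,\P(dX)\sum_{n\ge0}\frac1{n!}\prod_{i=1}^nU(r_i,s_i)\,dr_i\,ds_i .
\end{equation}
Call a time a cut if no interval covers it. The weight in \eqref{eq:joint} factorizes at a cut,
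so a given $s\in(0,t)$ is a cut with probability $Z_sZ_{t-s}/Z_t$. For $d\ge5$ the mean number of
intervals covering $s$ is at most $C$, whatever $X$ is. Therefore
\[
cZ_t\le Z_sZ_{t-s}\le Z_t .
\]
By Fekete's lemma there is $\mu$ such that $\phi(t)=e^{\mu t}Z_t$ takes values in $[c,1]$.

Let $h_s(\xi)$ be the probability of survival for time $s$ when the initial trap configuration
is $\xi$. The trap field seen from $X$ is stationary and reversible, so
$Z_{s+s'}=\E^\xi[h_sh_{s'}]$. By the Cauchy--Schwarz inequality $\phi$ is log-convex. Being
bounded, it is nonincreasing, and it has a positive limit at infinity.

A block of length $n\ge1$ is a path on $[0,n]$ together with a family of intervals which covers
$1,\dots,n-1$. Give it the weight \eqref{eq:joint} for $t=n$, with $Z_n^{-1}$ replaced by
$e^{\mu n}$. Let $f_n$ be the total weight of the blocks of length $n$. Then
\[
\phi(n)=\sum_{k=1}^nf_k\,\phi(n-k),\qquad\phi(0)=1 .
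\]
Since $c\le\phi\le1$, generating functions show that $\sum f_n=1$ and $\sum nf_n<\infty$. Let
$\mathbb{Q}$ be the law of a concatenation of independent blocks with this distribution.

\subsubsection{Identification of the limit}

Fix $\eta\in(0,1/2)$ and let $\tau$ be the first integer cut after $(1-\eta)t$. On
$\{\tau\le t\}$, the law \eqref{eq:joint} of the configuration up to $\tau$ has density
$\phi(t-\tau)/\phi(t)$ with respect to $\mathbb{Q}$. Under $\mathbb{Q}$ we have
$\tau/t\to1-\eta$ in probability, so this density tends to $1$. Hence the total variation
distance between the laws of $(X_s)_{s\le(1-\eta)t}$ under $\P_t$ and under $\mathbb{Q}$ tends to
zero.

By \eqref{eq:tight}, $\|X\|_{t/2}/\sqrt t$ is then tight under $\mathbb{Q}$. So the sum of $n$ block
displacements, divided by $\sqrt n$, is tight. These displacements are independent, identically
distributed and symmetric, so they have finite variance. By the symmetries of the lattice their
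covariance matrix is a multiple of the identity. It is not zero, because a block with a single
jump has positive weight.

Donsker's theorem and the law of large numbers for the block lengths now show that the rescaled
path, observed at the integer cuts, converges on $[0,1-\eta]$ to $\sigma B$ with
$\sigma\in(0,\infty)$. The gaps between the cuts are $o(t)$. By \eqref{eq:tight} the whole path
has the same limit, and we may let $\eta\to0$. Theorem \ref{thm:ip} is proved.

\section{Appendix}

We justify the random walk estimates used above.

\begin{proof}[Proof of Fact \ref{fact:kernel}]
The Fourier transform of $p_u$ is $\exp\{-\lambda\sum_k(1-\cos z_k)\}$, where $\lambda=\rho u/d$.
This gives the bounds on $p_u$ and its differences.

The coordinates of a trap are independent. Let $g$ be the one-dimensional kernel at time $u>0$.
Integration by parts in its Fourier integral gives $g(n-1)-g(n+1)=2ng(n)/\lambda$. By the
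reflection principle, the one-dimensional killed kernel between $a,b\ge1$ is
\[
g(a-b)-g(a+b)=\frac2\lambda\sum_nn\,g(n),\qquad n=|a-b|+1,\ |a-b|+3,\ \dots,\ a+b-1 .
\]
These values of $n$ add up to $ab$. By the local limit theorem, $g\le C(1+u)^{-1/2}$, and
$g(n)\ge cu^{-1/2}$ for $u\ge1$ and $|n|\le2K\sqrt u$. This gives the bounds on $q_u$ in parts 1
and 2; for $u<1$ the upper bound is trivial. The survival probability from $a$ is
$\sum_{-a<n\le a}g(n)$, which gives part 3.

For part 4, suppose first that the trap starts within distance $t^2/2$ of the given point. The
potential kernel of the planar walk is $c\log|x|_2+\text{const}+O(|x|_2^{-2})$, where $|x|_2$ is
the Euclidean norm \cite[Section 4.4]{LL}. By optional stopping, the trap reaches distance $t^2$
before distance $R$ with probability at least $c/\log t$. The probability that it moves by
$t^2/4$ within time $t$ is $O(t^{-3})$. This proves the claim, and the last estimate also covers
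more distant starting points.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADS1} S. Athreya, A. Drewitz and R. Sun, Subdiffusivity of a random walk among a
Poisson system of moving traps on $\Z$, Math. Phys. Anal. Geom. 20 (2017).
\bibitem{ADS2} S. Athreya, A. Drewitz and R. Sun, Random walk among mobile/immobile traps: a
short review, in: Sojourns in Probability Theory and Statistical Physics III, Springer, 2019.
\bibitem{ADS3} S. Athreya, A. Drewitz and R. Sun, An invariance principle for a random walk
among moving traps via thermodynamic formalism, arXiv preprint.
\bibitem{BP} V. Betz and S. Polzer, A functional central limit theorem for polaron path
measures, Comm. Pure Appl. Math. 75 (2022).
\bibitem{BSS} V. Betz, T. Schmidt and M. Sellke, Mean square displacement of Brownian paths
perturbed by bounded pair potentials, arXiv preprint.
\bibitem{B} P. Billingsley, Convergence of Probability Measures, Wiley, New York, 1968.
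\bibitem{BGT} T. Bojdecki, L.G. Gorostiza and A. Talarczyk, Limit theorems for occupation time
fluctuations of branching systems I: Long-range dependence, Stoch. Proc. Appl. 116 (2006),
pp. 1--18.
\bibitem{CP} O. Cohen-Alloro and R. Peled, Rarity of extremal edges in random surfaces and other
theoretical applications of cluster algorithms, Ann. Appl. Probab. 30 (2020).
\bibitem{DGRS} A. Drewitz, J. G\"artner, A.F. Ram\'{\i}rez and R. Sun, Survival probability of a
random walk among a Poisson system of moving traps, in: Probability in Complex Physical Systems,
Springer, 2012, pp. 119--158.
\bibitem{KS} D.G. Kelly and S. Sherman, General Griffiths' inequalities on correlations in Ising
ferromagnets, J. Math. Phys. 9 (1968), pp. 466--484.
\bibitem{LL} G.F. Lawler and V. Limic, Random Walk: A Modern Introduction, Cambridge University
Press, 2010.
\bibitem{Mi} P. Mi\l o\'s, Occupation time fluctuations of Poisson and equilibrium finite
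variance branching systems, Probab. Math. Statist. 27 (2007).
\bibitem{MV} C. Mukherjee and S.R.S. Varadhan, Identification of the polaron measure I: Fixed
coupling regime and the central limit theorem for large times, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Oz} M. \"Oz, Subdiffusivity of Brownian motion among a Poissonian field of moving traps,
ALEA Lat. Am. J. Probab. Math. Stat. 16 (2019).
\bibitem{PS} Y. Peres and P. Sousi, An isoperimetric inequality for the Wiener sausage, Geom.
Funct. Anal. 22 (2012).
\bibitem{W} U. Wolff, Collective Monte Carlo updating for spin systems, Phys. Rev. Lett. 62
(1989), pp. 361--364.
\end{thebibliography}

\end{document}
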